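\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{latexsym}

\newenvironment{remark}{\begin{trivlist}\item[]{\bf Remark:} }
{\end{trivlist}}
\newenvironment{example}{\begin{trivlist}\item[]{\bf Example:} }
{\end{trivlist}}
\newenvironment{proof}{\begin{trivlist}\item[]{\bf Proof:} }
{\hfill $\Box$ \end{trivlist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\Re{\mathop{\rm Re}\nolimits}
\def\vol{\mathop{\rm vol}\nolimits}

\begin{document}
\title{Stable forms and their cohomology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Hitchin's volume functional on closed stable $3$-forms of type $G_2$ in a prescribed cohomology class. We construct compact $7$-manifolds on which such a form is exact, and so settle the existence question for compact exact $G_2$-structures. On these manifolds every class contains stable forms. For $2$-connected manifolds of holonomy $G_2$ with torsion-free cohomology and $b_3\ge 3$ we determine, up to finitely many orbits of rays, which classes contain a critical point, and we show that most of these contain infinitely many. We also exhibit metrics of holonomy $G_2$ in whose class the functional is unbounded above.
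\end{abstract}

\section{Introduction}

Stokes' theorem shows at once that a symplectic form on a compact manifold is never exact. In seven dimensions the natural analogue of a symplectic form is a closed \textit{positive} $3$-form, one which is stable with stabilizer $G_2$ at each point. It has long been asked whether such a form must also have a non-zero cohomology class. We shall see that it need not.

The question belongs to the variational theory of \cite{H1}, \cite{H2}. A positive form $\varphi$ on a compact oriented $7$-manifold $M$ defines a metric, and hence a total volume $V(\varphi)$. Theorem 1 of \cite{H2} identifies the critical points of $V$ on a cohomology class with the metrics whose holonomy lies in $G_2$, and by \cite{H1} they are local maxima. This resembles Hodge theory. But Hodge theory also tells us that every class has exactly one harmonic representative, and that it is a global extremum. So we ask: what happens in a \textit{prescribed} class?
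\vskip .25cm
The first issue is whether the functional has a domain at all. For $G_2$ $4$-forms \cite{CN1}, for $SL(3,\mathbf{C})$ $3$-forms \cite{D1} and in several other cases \cite{M2}, an $h$-principle provides closed stable forms in every class once the topological obstructions vanish. The method does not apply to positive $3$-forms. The trivial class contains no critical point, and it has been an open problem whether it can contain any positive form \cite{FMR}, \cite{Ke}. The known results are negative: for instance Fino, Mart\'{\i}n-Merch\'an and Raffero \cite{FMR} exclude invariant examples on all compact quotients of Lie groups. Our main result (Theorem \ref{exact}) is:

\begin{itemize}
\item there are infinitely many compact $7$-manifolds which carry an exact positive $3$-form,
\item on each of them every class in $H^3(M,\mathbf{R})$ contains closed positive forms, of arbitrarily large volume.
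\end{itemize}

The examples are products $X^4\times Y^3$, where $Y$ is the unit tangent bundle of a hyperbolic surface. Closed invariant forms on products of $SL(2,\mathbf{R})$ with a solvable group were found by Fino and Raffero \cite{FR}, and our algebra is of the same kind. The difference lies in $X$, which is built from a sphere-filling curve of Cannon and Thurston \cite{CT}. This four-manifold, and the idea of parametrizing the curve by area, are taken from the recent counterexample of Fenley, Mann and Potrie \cite{FMP} to Verjovsky's conjecture on Anosov flows. They attribute the parametrization to an idea of Tholozan. What we add is that a natural $3$-form on $X$ is exact, and that it generates a $G_2$-structure on $X\times Y$.
\vskip .25cm
We then turn to manifolds which do have critical points. Joyce \cite{J} showed that the classes of holonomy $G_2$ metrics form an open subset of the half-space $\langle p_1(M)\cup c,[M]\rangle<0$. Call a class \textit{irrational} if it is not a real multiple of a rational one. Suppose that $M$ has holonomy $G_2$, is $2$-connected with torsion-free cohomology, and has $b_3\ge 3$. We find (Theorem \ref{crit}):

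\begin{itemize}
\item every class in Joyce's half-space contains a critical point, apart from at most finitely many diffeomorphism orbits of rational rays,
\item every irrational class in the half-space contains infinitely many, and their volumes are dense in an interval.
\end{itemize}

The proof uses the classification of Crowley and Nordstr\"om \cite{CN2}, in the spirit of Verbitsky's ergodic argument for hyperk\"ahler manifolds \cite{V}.

Finally, Bryant \cite{Br} raised the possibility that $V$ might be unbounded above on the class of a torsion-free structure (see also \cite{D2}). Unboundedness has been proved on certain manifolds which have no such structure \cite{Br}, \cite{M1}. We show (Theorem \ref{unbounded} and the example after it):

\begin{itemize}
\item there are compact manifolds of holonomy $G_2$ for which $V$ is unbounded above on the class of the defining $3$-form.
\end{itemize}

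The statement one would most like to have is that every class on every compact spin $7$-manifold contains a closed positive form. We do not prove or disprove this. Our exact examples are aspherical and have $b_3>0$, so the case of $S^7$ (see \cite{FF}) remains open. Also, our results on critical points concern a whole cohomology class, and we make no claim about a single connected component of its positive forms.

\section{The linear algebra of positive forms}

A $3$-form on a $7$-dimensional real vector space is \textit{positive} if it can be written
\begin{equation}\label{normal}
\varphi=\eta\wedge\omega+\Re(\vartheta_1\wedge\vartheta_2\wedge\vartheta_3),\qquad \omega=\frac{i}{2}\sum_{j=1}^3\vartheta_j\wedge\bar\vartheta_j
\end{equation}
where $\eta$ and the real and imaginary parts of the $\vartheta_j$ form a basis of the dual space. The positive forms are an open orbit of $GL(7,\mathbf{R})$. The form $\varphi$ determines the inner product for which this basis is orthonormal, and the volume form $\phi(\varphi)=\eta\wedge\omega^3/6$. When an orientation has been given we require $\phi(\varphi)>0$. On a compact manifold we put
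$$V(\varphi)=\int_M\phi(\varphi),$$
which is homogeneous of degree $7/3$.

The orbit is not convex, but there are two ways in which we can move arbitrarily far inside it.

\begin{lemma}\label{scale}
Let $\varphi$ be positive.
\begin{enumerate}
\item Suppose $\varphi=\eta\wedge\omega+\rho$ where $\eta(n)=1$, $\iota(n)\omega=0$ and $\iota(n)\rho=0$ for some vector $n$. Then $\lambda\,\eta\wedge\omega+\rho$ is positive for all $\lambda>0$.
\item Suppose $\varphi$ restricts to zero on a $4$-dimensional subspace $C$. Let $\theta$ be the unit volume form of $C^{\perp}$, oriented so that $\varphi$ is positive on it. Then $\varphi+h\theta$ is positive for all $h\ge 0$, with volume form $(1+h)^{1/3}\phi(\varphi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, apply the linear map which multiplies $\eta$ by $\lambda$ and fixes the annihilator of $n$.

In the second part $C$ is coassociative, and $G_2$ acts transitively on such subspaces \cite{HL}. So we may suppose that $C$ is given by $\eta=\vartheta_1=0$ in (\ref{normal}), and then $\theta=\frac{i}{2}\eta\wedge\vartheta_1\wedge\bar\vartheta_1$. Multiply $\eta,\vartheta_1$ by $a=(1+h)^{1/3}$ and $\vartheta_2,\vartheta_3$ by $a^{-1/2}$. This takes $\varphi$ to $\varphi+h\theta$ and multiplies the volume form by $a$.
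\end{proof}

\section{Foliations}

The first part of the lemma suggests looking for positive forms on a manifold with a foliation of codimension one, since errors in the transverse direction can then be scaled away. This matters because our foliation will not be smooth.

By a \textit{foliated manifold} we shall mean a $C^1$ manifold with charts $(q,s)\in\mathbf{R}^k\times\mathbf{R}$ whose transition functions are locally of the form
$$(q,s)\mapsto(g_1(q),g_2(s))$$
with $g_1$ smooth, and $g_2$ increasing and $C^1$. A function is \textit{leafwise smooth} if its $q$-derivatives of all orders exist and are continuous in $(q,s)$. A \textit{leafwise form} is one which does not involve $ds$, and $d_L$ denotes the exterior derivative in the variables $q$. Normalizing bump functions in the charts gives partitions of unity which are both $C^1$ and leafwise smooth.

We shall work with continuous forms whose distributional exterior derivative is continuous. We call these \textit{regular}, and collect their properties in the Appendix. In particular, if $\alpha$ is a leafwise smooth leafwise form, then $ds\wedge\alpha$ is regular and
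\begin{equation}\label{transverse}
d(ds\wedge\alpha)=-ds\wedge d_L\alpha.
\end{equation}
By Whitney's theorem a $C^1$ manifold has a compatible smooth structure, and we fix one. The foliated charts need not be smooth for it.

\begin{theorem}\label{criterion}
Let $M$ be a compact foliated $7$-manifold, and $\eta$ a $1$-form given in each chart by $u\,ds$ with $u>0$ leafwise smooth. Let $\omega$ and $\beta$ be leafwise smooth leafwise $2$-forms such that $\Theta=\eta\wedge\omega$ is closed and
$$\eta\wedge\omega+d_L\beta$$
is positive everywhere. Then the class $[\Theta]\in H^3(M,\mathbf{R})$ contains a smooth closed positive form.
\end{theorem}
\begin{proof}
Take a finite $C^1$ partition of unity $\chi_j$ subordinate to foliated charts. In the $j$th chart mollify the coefficients of $\beta$ in the variable $s$. This gives a leafwise form $\beta_j$, smooth in that chart, with $\beta_j$ and $d_L\beta_j$ as close as we wish to $\beta$ and $d_L\beta$ on the support of $\chi_j$. The form $\beta'=\sum\chi_j\beta_j$ is regular, and we can write
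$$d\beta'=\rho+\eta\wedge\delta$$
with $\rho$ and $\delta$ continuous leafwise forms. Since $\sum d_L\chi_j=0$,
$$\rho-d_L\beta=\sum_j d_L\chi_j\wedge(\beta_j-\beta)+\sum_j\chi_j(d_L\beta_j-d_L\beta).$$
Positivity is an open condition and $M$ is compact, so we can choose the $\beta_j$ so that $\eta\wedge\omega+\rho$ is positive. Fix this choice.

The form $\delta$ may be large but it is bounded, so $\eta\wedge(\omega+\delta/\lambda)+\rho$ is positive for a sufficiently large constant $\lambda$. From Lemma \ref{scale}, so is
$$\lambda\,\eta\wedge(\omega+\delta/\lambda)+\rho=\lambda\Theta+d\beta'.$$
Thus $\Theta+d\beta'/\lambda$ is a continuous closed positive form in the class $[\Theta]$. It is a uniform limit of smooth closed forms in the same class (see the Appendix), and these are eventually positive.
\end{proof}

\begin{remark}
The condition $d\Theta=0$ makes $\omega$ conformally symplectic on each leaf, with Lee form given by the holonomy of the foliation. Bertelson and Meigniez \cite{BM} have used such structures to deform foliations into contact structures.
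\end{remark}

\section{A four-manifold}

Let $N=\mathbf{H}^3/\Gamma$ be a compact oriented hyperbolic $3$-manifold with $b_1(N)=1$ which fibres over the circle, with fibre $F$.

\begin{example}
On a surface of genus $2$ take a pseudo-Anosov map which acts trivially on homology \cite{T1}. Compose it with the hyperelliptic involution, which is central in the mapping class group. The result is pseudo-Anosov and acts as $-1$ on $H_1$, so its mapping torus has $b_1=1$. The mapping torus is hyperbolic by \cite{T2}.
\end{example}

The group $\Gamma$ acts by conjugation on $\pi_1(F)$, and hence by orientation-preserving homeomorphisms on the circle at infinity $S^1$ of the universal cover of $F$. This extends the Fuchsian action of $\pi_1(F)$, so every orbit is dense. The theorem of Cannon and Thurston \cite{CT} gives a continuous $\Gamma$-equivariant surjection
$$f:S^1\rightarrow S^2=\partial\mathbf{H}^3.$$
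Each point has finitely many preimages (see \cite{CT}, or \cite[Corollary 1.5]{FMP}).

We use the ball model of $\mathbf{H}^3$. Write $dA$ for the area measure on $S^2$ and $|D\gamma(\xi)|$ for the conformal factor of $\gamma\in\Gamma$ at $\xi\in S^2$. The next lemma is the parametrization used in \cite{FMP}, and we include a proof.

\begin{lemma}\label{area}
There is a coordinate $s\in\mathbf{R}/4\pi\mathbf{Z}$ on $S^1$ such that $f$ pushes the measure $ds$ forward to $dA$, and each $\gamma\in\Gamma$ acts as a $C^1$ diffeomorphism with
$$\gamma'(s)=|D\gamma(f(s))|^2.$$
\end{lemma}
\begin{proof}
For a Borel set $B\subset S^1$ let $n_B(\xi)$ be the number of points in $B\cap f^{-1}(\xi)$, and put $n=n_{S^1}$, so that $1\le n<\infty$. If $B$ is a half-open arc, divide it into $2^k$ equal half-open arcs. Their images are $\sigma$-compact, and the sum of the characteristic functions of the images increases to $n_B$ as $k\rightarrow\infty$. Thus $n_B$ is measurable, and by the monotone class theorem the same holds for every Borel set. Define a measure on $S^1$ by
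$$m(B)=\int_{S^2}\frac{n_B}{n}\,dA.$$
Then $f_*m=dA$, and in particular $m$ has no atoms. Since $n_{\gamma B}(\gamma\xi)=n_B(\xi)$ and $n(\gamma\xi)=n(\xi)$, a change of variable gives
\begin{equation}\label{density}
m(\gamma B)=\int_{S^2}\frac{n_B}{n}\,|D\gamma|^2\,dA=\int_B\left(|D\gamma|\circ f\right)^2dm.
\end{equation}
The support of $m$ is therefore invariant, and so is the whole circle. It follows that the measure of the arc from a base point is a coordinate $s$ on $S^1$. The last integrand in (\ref{density}) is continuous and positive, which proves the formula.
\end{proof}

We now have a compact oriented foliated manifold
$$X_0=(\mathbf{H}^3\times S^1)/\Gamma$$
whose leaves are the images of $\mathbf{H}^3\times\{s\}$. It is a circle bundle $\pi:X_0\rightarrow N$.

Let $P(p,\xi)=(1-|p|^2)/|p-\xi|^2$ be the Poisson kernel. It satisfies
$$P(\gamma p,\gamma\xi)\,|D\gamma(\xi)|=P(p,\xi),$$
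and $P(p,\xi)^2dA(\xi)$ corresponds, by following geodesics, to the round measure on the unit tangent sphere at $p$. From Lemma \ref{area} the $1$-form
$$\eta=P(p,f(s))^2ds$$
descends to $X_0$. So does the leafwise unit vector field $v$ which at $(p,s)$ points towards $f(s)$. Let $\nu$ be the leafwise $1$-form dual to $v$, and put $\sigma=\iota(v)\vol$, where $\vol$ is the hyperbolic volume form. All of these are leafwise smooth, because $f$ is continuous.

To calculate on a single leaf, take oriented upper half-space coordinates $(x_1,x_2,y)$ with $f(s)$ at infinity. Then $P$ is a constant multiple of $y$ and
$$v=y\frac{\partial}{\partial y},\qquad \nu=\frac{dy}{y}=d_L\log P,\qquad \sigma=\frac{dx_1\wedge dx_2}{y^2}.$$
Hence $d_L(P^2\sigma)=0$, and from (\ref{transverse}) the $3$-form
$$\Xi=\eta\wedge\sigma$$
is regular and closed. The fact that $f$ fills the sphere evenly now has a cohomological consequence.

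\begin{lemma}\label{null}
The class $[\Xi]\in H^3(X_0,\mathbf{R})$ is zero. Moreover $b_2(X_0)=0$.
\end{lemma}
\begin{proof}
Over $F$ the circle bundle is the unit tangent bundle, so its Euler class is non-zero in $H^2(N,\mathbf{R})$. From the Gysin sequence, $\pi^*:H^1(N,\mathbf{R})\rightarrow H^1(X_0,\mathbf{R})$ is an isomorphism. Thus $b_1(X_0)=b_3(X_0)=1$, and since the Euler characteristic vanishes, $b_2(X_0)=0$.

Let $a$ be a closed $1$-form on $N$. We have $\sigma\wedge\pi^*a=a(v)\vol$, so
$$\int_{X_0}\Xi\wedge\pi^*a=\pm\int_N\left(\int_{S^1}a(v)\,P(p,f(s))^2ds\right)\vol.$$
From Lemma \ref{area}, the inner integral is the integral of the linear function $a$ over the unit tangent sphere at $p$ with its round measure. This is zero. So $[\Xi]$ annihilates $H^1(X_0,\mathbf{R})$ and vanishes by Poincar\'e duality.
\end{proof}

Let $E$ be the oriented plane bundle orthogonal to $v$ in the leaves. Since $b_2(X_0)=0$ its Euler class is torsion, so $E$ is isomorphic to a flat complex line bundle with finite holonomy. It therefore becomes trivial on a finite covering $X$ of $X_0$. We pull everything back to $X$, where $\Xi$ is still exact.

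Choose a leafwise smooth unit section $w$ of $E$ over $X$. Such a section is obtained from a continuous one by approximating with a leafwise smooth vector field, projecting to $E$ and normalizing. Put $w'=v\times w$ and define leafwise $1$-forms
$$\zeta=\langle w,\cdot\rangle+i\langle w',\cdot\rangle,\qquad\kappa=\langle\nabla w,w'\rangle$$
using the metric and Levi-Civita connection of the leaves. In half-space coordinates the fields $e_j=y\,\partial/\partial x_j$ satisfy $\langle\nabla e_1,e_2\rangle=0$. Writing locally $w=\cos\psi\,e_1+\sin\psi\,e_2$, we get $\zeta=e^{-i\psi}(dx_1+i\,dx_2)/y$ and $\kappa=d_L\psi$. Thus
\begin{equation}\label{structureX}
d_L\zeta=-(\nu+i\kappa)\wedge\zeta,\qquad d_L\kappa=0,\qquad\sigma=\frac{i}{2}\zeta\wedge\bar\zeta.
\end{equation}

\section{Exact positive forms}

Let $Y$ be the unit tangent bundle of a compact oriented hyperbolic surface. The connection form and the tautological form give a global coframe, consisting of a real $1$-form $\epsilon$ and a complex $1$-form $\tau$, with
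\begin{equation}\label{structureY}
d\tau=-i\epsilon\wedge\tau,\qquad d\epsilon=\frac{i}{2}\tau\wedge\bar\tau.
\end{equation}
Over the upper half-plane $\{a+ib:b>0\}$, with an angular coordinate $t$, they are $\tau=e^{it}(da+i\,db)/b$ and $\epsilon=da/b-dt$. We can now prove the main theorem.

\begin{theorem}\label{exact}
The compact $7$-manifold $M=X\times Y$ carries a smooth exact positive $3$-form. With the orientation this defines, every class in $H^3(M,\mathbf{R})$ contains closed positive forms. On each class $V$ is unbounded above and has no critical point.
\end{theorem}
\begin{proof}
Foliate $M$ by the products of the leaves of $X$ with $Y$. Put
$$\mu=\epsilon+\kappa,\qquad\vartheta=\sqrt{2}\,(\nu+i\mu).$$
Then $\eta$ and the real and imaginary parts of $\vartheta,\zeta,\tau$ form a coframe on $M$. Define the leafwise forms
$$\omega=\frac{i}{2}(\vartheta\wedge\bar\vartheta+\zeta\wedge\bar\zeta+\tau\wedge\bar\tau),\qquad\beta=-\sqrt{2}\,\Re(\zeta\wedge\tau).$$
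From (\ref{structureX}) and (\ref{structureY}),
$$d_L(\zeta\wedge\tau)=-(\nu+i\kappa)\wedge\zeta\wedge\tau+i\zeta\wedge\epsilon\wedge\tau=-(\nu+i\mu)\wedge\zeta\wedge\tau.$$
Therefore
$$\eta\wedge\omega+d_L\beta=\eta\wedge\omega+\Re(\vartheta\wedge\zeta\wedge\tau),$$
which is the normal form (\ref{normal}) and so is positive.

Next consider $\Theta=\eta\wedge\omega$. We have $d_L(P^2)=2P^2\nu$ and $d_L\mu=\frac{i}{2}\tau\wedge\bar\tau$, and also $\frac{i}{2}\vartheta\wedge\bar\vartheta=2\nu\wedge\mu$. So from (\ref{transverse})
$$d(\eta\wedge\mu)=-ds\wedge d_L(P^2\mu)=-\eta\wedge\frac{i}{2}(\vartheta\wedge\bar\vartheta+\tau\wedge\bar\tau).$$
The remaining term of $\Theta$ is $\eta\wedge\frac{i}{2}\zeta\wedge\bar\zeta=\Xi$, and hence
$$\Theta=\Xi-d(\eta\wedge\mu).$$
Thus $\Theta$ is closed, and from Lemma \ref{null} its class is zero. Theorem \ref{criterion} now gives a smooth exact positive form $\varphi$.

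If $\alpha$ is any smooth closed $3$-form, then $\alpha+\lambda\varphi=\lambda(\varphi+\alpha/\lambda)$ is positive for large $\lambda$ and lies in the class $[\alpha]$. Its volume is asymptotic to $\lambda^{7/3}V(\varphi)$. Finally, a critical point would give a Ricci-flat metric, and then $\pi_1(M)$ would be virtually abelian by the Cheeger--Gromoll theorem. But $\pi_1(M)$ surjects onto a hyperbolic surface group.
\end{proof}

Varying the genus of the surface changes $b_1(M)$, so we obtain infinitely many manifolds.

\begin{remark}
The orbits of $v$ form the topological Anosov flow of \cite{FMP}, and $\Xi$ is the flux of an invariant volume. For a suspension flow the flux through the cross-section is non-zero, so the analogue of Lemma \ref{null} is false. This is why a counterexample to Verjovsky's conjecture appears, although the proof uses none of its dynamical properties.
\end{remark}

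\begin{remark}
A positive form restricts to the volume form on an associative submanifold. The exact structures of the theorem therefore have no compact associative submanifolds without boundary.
\end{remark}

\section{Critical points}

From now on $M$ is a compact oriented $2$-connected $7$-manifold, with $H^4(M,\mathbf{Z})$ torsion-free and $b_3(M)\ge 3$, on which $V$ has at least one critical point. Since $M$ is simply connected, every critical point has holonomy equal to $G_2$. For $c\in H^3(M,\mathbf{R})$ put
$$\ell(c)=-\langle p_1(M)\cup c,[M]\rangle.$$
We need three known facts.

\begin{itemize}
\item If $\varphi$ is a critical point then $\ell([\varphi])>0$ \cite[Proposition 10.2.7]{J}.
\item A critical point extends to a smooth family of critical points parametrized by their classes, which fill a neighbourhood of $[\varphi]$ \cite[Theorem 10.4.4]{J}. The volume is a smooth function $\mathcal{V}$ on this neighbourhood, homogeneous of degree $7/3$, with non-degenerate Hessian \cite{H1}.
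\item Every automorphism of $H^4(M,\mathbf{Z})$ which fixes $p_1(M)$ is induced by an orientation-preserving diffeomorphism. This is the torsion-free case of \cite[Theorem 1.3]{CN2}, in which the quadratic and Eells--Kuiper invariants impose no further condition.
\end{itemize}

By Poincar\'e duality, the last of these says that every automorphism of $H^3(M,\mathbf{Z})$ preserving $\ell$ is induced by such a diffeomorphism. Let $G$ be the group of these automorphisms. Choose integral coordinates $x_0,\dots,x_n$ on $H^3(M,\mathbf{R})$ such that $\ell$ is a positive multiple of $x_0$, and note that $n\ge 2$. By scaling we need only consider the affine hyperplane
$$\mathcal{A}=\{x_0=1\}.$$
On $\mathcal{A}$ the group $G$ contains the maps $x_j\mapsto x_j\pm1$ and $x_j\mapsto x_j\pm x_i$, for distinct $i,j\ge 1$, which leave the other coordinates fixed.

\begin{lemma}\label{orbits}
Let $U\subset\mathcal{A}$ be open and non-empty. There is an integer $Q$ such that the $G$-orbit of $c\in\mathcal{A}$ meets $U$, unless all the coordinates of $c$ are rational with denominator at most $Q$.
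\end{lemma}
\begin{proof}
Say that an irrational number has infinite denominator. If $x$ has denominator greater than $r$, then $\mathbf{Z}+\mathbf{Z}x$ is either dense or has spacing less than $1/r$.

The set $U$ contains a product $I_1\times\dots\times I_n$ of open intervals of some length $\varepsilon$. The numbers of denominator at most $1/\varepsilon$ form a discrete periodic set, so each $I_j$ contains at most $K$ of them for some $K$. Take $Q>(K+2)/\varepsilon$.

Suppose that some coordinate of $c$, say $x_1$, has denominator greater than $Q$. Then every coset of $\mathbf{Z}+\mathbf{Z}x_1$ has more than $K$ points in each $I_j$. Keeping $x_1$ fixed, we can therefore move $x_j$ into $I_j$ for all $j\ge2$, in such a way that the new $x_2$ has denominator greater than $1/\varepsilon$. Now add a suitable element of $\mathbf{Z}+\mathbf{Z}x_2$ to $x_1$ to move it into $I_1$.
\end{proof}

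\begin{theorem}\label{crit}
No class with $\ell\le0$ contains a critical point of $V$. Every class with $\ell>0$ contains one, with the possible exception of finitely many $G$-orbits of rays through rational classes. Every irrational class with $\ell>0$ contains infinitely many, and the critical values of $V$ on it are dense in an open interval.
\end{theorem}
\begin{proof}
The first statement is Joyce's inequality. Scale a critical point so that its class lies in $\mathcal{A}$, and let $U$ be a ball around it in $\mathcal{A}$ on which $\mathcal{V}$ is defined. The pull-back of a critical point by an orientation-preserving diffeomorphism is a critical point with the same volume. So if the orbit of $c\in\mathcal{A}$ meets $U$ at $c'$, then $c$ contains a critical point of volume $\mathcal{V}(c')$. The exceptions allowed by Lemma \ref{orbits} are rational, and finite in number modulo the integer translations in $G$. This proves the second statement.

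If $\mathcal{V}$ were constant on $U$, then by homogeneity it would be a multiple of $x_0^{7/3}$ on an open set, and its Hessian would have rank one. Hence $\mathcal{V}(U)$ contains an open interval $J$. An irrational class in $\mathcal{A}$ has an irrational coordinate, so by Lemma \ref{orbits} its orbit meets every non-empty open subset of $\mathcal{A}$. In particular it meets $U\cap\mathcal{V}^{-1}(J')$ for every open subinterval $J'\subset J$.
\end{proof}

\begin{remark}
Metrics with different volumes are not isometric. So in these classes the holonomy $G_2$ metric is far from unique, and infinitely many of the local maxima of $V$ fail to be global maxima.
\end{remark}

\section{Unbounded volume}

The second part of Lemma \ref{scale} lets us increase the volume along a family of coassociative submanifolds, in the manner of inflation in symplectic topology. This changes the cohomology class. When the submanifolds are tori, however, a diffeomorphism will undo the change. We keep the assumptions and notation of the previous section.

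\begin{theorem}\label{unbounded}
Let $\varphi$ be a closed positive form on $M$ with $\ell([\varphi])>0$. Suppose that $M$ has an open subset $T^4\times D^3$, with $D^3$ an open ball, such that $\varphi$ restricts to zero on each torus $T^4\times\{x\}$. Then $V$ is unbounded above on the class $[\varphi]$, and on every irrational class with $\ell>0$.
\end{theorem}
\begin{proof}
We may assume $[\varphi]\in\mathcal{A}$. Orient $D^3$ by the restriction of $\varphi$ to the normal spaces of the tori. Let $\alpha$ be the pull-back of a non-negative compactly supported $3$-form on $D^3$ of integral one, extended by zero to $M$. Then $\alpha$ is closed and, in the notation of Lemma \ref{scale}, $\alpha=h\theta$ for a function $h\ge0$ which is not identically zero. So for each positive integer $k$ the form $\varphi+k\alpha$ is closed and positive, and
$$V(\varphi+k\alpha)=\int_M(1+kh)^{1/3}\phi(\varphi)\rightarrow\infty\quad\mbox{as }k\rightarrow\infty.$$

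The class $z=[\alpha]$ is integral and Poincar\'e dual to one of the tori, suitably oriented. The torus has trivial tangent and normal bundles, so $\ell(z)=0$. It follows that
$$c\mapsto c-x_0(c)\,z$$
belongs to $G$, and so is induced by an orientation-preserving diffeomorphism $g$. The forms $(g^k)^*(\varphi+k\alpha)$ all lie in the class $[\varphi]$, and their volumes tend to infinity.

For any $R$, the set of classes in $\mathcal{A}$ containing a closed positive form of volume greater than $R$ is open and $G$-invariant, and we have just seen that it is non-empty. From Lemma \ref{orbits} it contains every irrational class in $\mathcal{A}$.
\end{proof}

\begin{example}
Take the twisted connected sum of two building blocks, each obtained by blowing up $\mathbf{C}P^3$ along the base curve of a generic pencil of quartics. Match them so that the two polarizing classes are orthogonal and span a primitive sublattice of the K3 lattice. The resulting manifold $M$ is $2$-connected, with torsion-free cohomology and $b_3=155$ \cite{Ko}, \cite{CHNP}.

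The gluing produces closed positive forms $\varphi_T$, and for large neck length $T$ the class $[\varphi_T]$ contains a form of holonomy $G_2$ \cite[Theorem 3.12]{CHNP}. On an open piece $S\times T^2\times(a,b)$ of the neck, with $S$ a hyperk\"ahler K3 surface, we have
$$\varphi_T=du_1\wedge dt\wedge du_2+du_1\wedge\omega^I+du_2\wedge\omega^J+dt\wedge\omega^K.$$
Here $u_1,u_2$ are coordinates on $T^2$, and $[\omega^I],[\omega^J]$ are real multiples of the two polarizing classes.

In the complex structure $K$ the holomorphic $2$-form is $\omega^I+i\omega^J$. Its real and imaginary parts span a rational plane in cohomology, so the Picard number is $20$. A K3 surface of Picard number at least $5$ has an elliptic fibration \cite[Chapter 11]{Hu}. Both $\omega^I$ and $\omega^J$ vanish on a smooth fibre $C$, so $\varphi_T$ vanishes on the $4$-torus $C\times T^2\times\{t\}$. Letting $t$ vary, and letting $C$ vary over a disc of regular values, gives the open set required in Theorem \ref{unbounded}.

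Thus $V$ is unbounded above on the class of this holonomy $G_2$ metric. Moreover, every irrational class with $\ell>0$ contains both infinitely many critical points and closed positive forms of arbitrarily large volume.
\end{example}

\section{Appendix: Regular forms}

\subsection{Local properties}

By mollification, a continuous form $\alpha$ on an open set in $\mathbf{R}^n$ is regular if and only if it is a locally uniform limit of smooth forms $\alpha_k$ for which $d\alpha_k$ also converges locally uniformly. It follows that $C^1$ functions are regular, and that exterior products of regular forms are regular and obey the Leibniz rule.

If $g$ is a $C^1$ map, approximate it locally in $C^1$ by smooth maps $g_k$. Then $g_k^*\alpha_k\rightarrow g^*\alpha$ and $d(g_k^*\alpha_k)\rightarrow g^*d\alpha$ locally uniformly. So $g^*\alpha$ is regular and $d\,g^*\alpha=g^*d\alpha$. Regular forms and their exterior derivatives are therefore well defined on a $C^1$ manifold, and may be computed in any $C^1$ chart.

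To obtain (\ref{transverse}), mollify $\alpha$ in the variable $s$. The formula holds for the resulting smooth forms, and both $ds\wedge\alpha$ and $ds\wedge d_L\alpha$ are locally uniform limits of their mollifications.

\subsection{Cohomology}

On a compact smooth manifold a closed regular form $\alpha$ is a closed current, and so has a de Rham class. Choose a smooth metric, with Hodge Laplacian $\Delta$. For $t>0$ the form $e^{-t\Delta}\alpha$ is smooth and closed. It has the same harmonic part as $\alpha$, and hence the same class. Since $\alpha$ is continuous, $e^{-t\Delta}\alpha\rightarrow\alpha$ uniformly as $t\rightarrow0$.

Passing to this limit, we see that the Poincar\'e pairing of closed regular forms is the integral of their exterior product, and that pull-back by a $C^1$ map induces the usual map on cohomology.

\end{document}
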